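\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{conjecture}[lemma]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbb H}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\sT}{\mathsf T}
\DeclareMathOperator{\sym}{sym}
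\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Rea}{Re}
\DeclareMathOperator{\Ima}{Im}

\title[Conditional equidistribution on every geodesic]
{Restricted quantum unique ergodicity on every geodesic under the Riemann and Ramanujan hypotheses}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Suppose that the generalized Riemann hypothesis and the Ramanujan conjecture hold. For an $L^2$-normalized Hecke--Maass cusp form $u$ on $\PSL_2(\ZZ)\backslash\HH$ and an arbitrary unit-speed geodesic $\ell$, we show that
\[
\int_a^b|u(\ell(s))|^2\dd s=\frac3\pi\bigl(1+\Phi_u(R_\ell)\bigr)(b-a)+o(1)
\]
as the eigenvalue grows. Here $\Phi_u(R_\ell)$ is an explicit finite Euler product if $\ell$ is closed or joins two cusps, and is zero for every other geodesic. With a smooth weight we obtain a formula that is uniform in $\ell$ and saves a power of the logarithm. The main step is to prove that $u(z)$ and $u(gz)$ decorrelate for every isometry $g\notin\PGL_2(\QQ)$.
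\end{abstract}
\maketitle

\section{Introduction}
Put
\[
G=\PSL_2(\RR),\qquad\Gamma=\PSL_2(\ZZ),\qquad X=\Gamma\backslash\HH,\qquad\dd\mu(z)=y^{-2}\dd x\dd y,
\]
and identify $\PGL_2(\RR)$ with the full isometry group of $\HH$. The letter $u$ always denotes a real Hecke--Maass cusp form on $X$ with Laplace eigenvalue $1/4+T^2$, Hecke eigenvalues $\lambda_u(n)$ and parity $\epsilon_u=\pm1$, scaled so that
\begin{equation}\label{eq:normalization}
\int_X|u(z)|^2\dd\mu(z)=1,\qquad u(-\overline z)=\epsilon_uu(z).
\end{equation}

By the quantum unique ergodicity (QUE) theorem of Lindenstrauss \cite{Lindenstrauss} and Soundararajan \cite{Sound}, the measures $|u|^2\dd\mu$ tend to $\frac3\pi\dd\mu$ as $T\to\infty$. The restricted QUE problem asks for the limiting behaviour of $|u|^2$ along a geodesic. Young solved this problem for Eisenstein series on vertical geodesics \cite{Young16,Young18} and made the following prediction for cusp forms \cite[Conjecture~1.3]{Young18}.

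\begin{conjecture}\label{conj:Young}
Let $x\in\RR$ and write $2x=a/q+\vartheta$ with $(a,q)=1$, $1\le q\le T^{1/4}$ and $|q\vartheta|\le T^{-1/4}$. For $\psi\in\Cc((0,\infty))$,
\[
\int_0^\infty\psi(y)|u(x+\ii y)|^2\frac{\dd y}y
=\frac3\pi\int_0^\infty\psi(y)\Bigl\{1+\epsilon_uB_q(u)J_0\Bigl(\frac{\vartheta T}y\Bigr)\Bigr\}\frac{\dd y}y+o(1),
\]
where $B_q(u)$ is an Euler product over the primes dividing $q$.
\end{conjecture}

Under the generalized Lindel\"of hypothesis (GLH), Sun and Zhang \cite[Theorem~1.2]{SZ} proved the case $x=0$ with error $O(T^{-1/4+\eps})$. Under the same hypothesis, Humphries \cite{Humphries} has announced a method for closed geodesics and for vertical geodesics over rational points. All of these geodesics are orbits of tori defined over $\QQ$, so their restriction integrals are moments of $L$-functions. There are only countably many of them. For other curves, Toth and Zelditch \cite{TZ} and Dyatlov and Zworski \cite{DZ} proved equidistribution on compact manifolds with ergodic geodesic flow, under an asymmetry condition and along a subsequence of density one. Christianson, Toth and Zelditch \cite{CTZ} showed that QUE passes to the Cauchy data on a curve, but this does not separate $u$ from its normal derivative.

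We treat all geodesics and all forms, assuming the generalized Riemann hypothesis (GRH) and the Ramanujan conjecture (RC) as stated in Section~\ref{sec:prelim}.

Represent $\gamma\in\PGL_2(\QQ)$ by a primitive integral matrix, and let $q(\gamma)=|\det\gamma|$. With $\lambda_u(p^{-1})=0$, define
\begin{equation}\label{eq:Phi}
\Phi_u(\gamma)=\epsilon_u^{\mathbf 1_{\det\gamma<0}}\prod_{p^a\Vert q(\gamma)}\frac{\lambda_u(p^a)-p^{-1}\lambda_u(p^{a-2})}{p^{a/2}(1+p^{-1})}.
\end{equation}
Set $\Phi_u(g)=0$ for $g\notin\PGL_2(\QQ)$. For $g,g'\in\PGL_2(\RR)$ let $r(g,g')=\min_\pm\|g\pm g'\|$, where the matrices are scaled to determinant $\pm1$ and the norm is Euclidean. We call $\gamma\in\PGL_2(\QQ)$ an \emph{approximant} of $g$ if
\[
q(\gamma)\le\log T,\qquad r(g,\gamma)\le T^{-3/4}.
\]
For $g$ in a fixed compact set and $T$ large, there is at most one.

Write a geodesic as $\ell(s)=g_\ell(\ii e^s)$ with $g_\ell\in G$, and let $R_\ell$ be the reflection in $\ell$. Then $R_\ell\in\PGL_2(\QQ)$ exactly when $\ell$ is closed on $X$ or joins two cusps. An approximant of $R_\ell$ has negative determinant, and its trace is an integer of size $o(1)$. It is therefore the reflection in a geodesic $\ell_0$.

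\begin{theorem}\label{thm:main}
Assume GRH and RC. There is an absolute constant $c>0$ such that, for fixed $\psi\in\Cc(\RR)$,
\begin{equation}\label{eq:main}
\int_\RR\psi(s)|u(\ell(s))|^2\dd s
=\frac3\pi\int_\RR\psi(s)\Bigl\{1+\Phi_u(R_{\ell_0})J_0\bigl(2T\dist(\ell(s),\ell_0)\bigr)\Bigr\}\dd s+O\bigl((\log T)^{-c}\bigr),
\end{equation}
uniformly in $u$ and for $g_\ell$ in a fixed compact set. Here $R_{\ell_0}$ is the approximant of $R_\ell$. If there is none, the term containing it is omitted.
\end{theorem}

For vertical geodesics this is the formula of Conjecture~\ref{conj:Young}, uniformly in $x$, with $B_q(u)$ equal to the product in \eqref{eq:Phi} for $q(\gamma)=q^2$.\footnote{Thus $B_p(u)=(\lambda_u(p^2)-p^{-1})/(p+1)$. The example displayed in the introduction of the arXiv version of \cite{Young18} has $1+\lambda_u(p)$ in place of $\lambda_u(p^2)$.} On the imaginary axis itself, the result of \cite{SZ} has a weaker hypothesis and a smaller error term.

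The size of a geodesic restriction was studied by Reznikov \cite{Reznikov}. Burq, G\'erard and Tzvetkov \cite{BGT} bounded its $L^2$ norm by $O(T^{1/4})$, and Marshall \cite{Marshall} obtained $O(T^{3/14+\eps})$ on compact arithmetic surfaces. Much better unconditional bounds are known on the imaginary axis \cite{GRS} and on closed geodesics \cite{AbouAli}. Under our hypotheses the norm can be evaluated on any segment.

\begin{corollary}\label{cor:interval}
Assume GRH and RC. For every fixed geodesic $\ell$ and fixed $a<b$,
\[
\int_a^b|u(\ell(s))|^2\dd s=\frac3\pi\bigl(1+\Phi_u(R_\ell)\bigr)(b-a)+o(1).
\]
Exclude the case where $R_\ell\in\PGL_2(\ZZ)$ and $u$ is odd, in which $u$ vanishes on $\ell$. Then the integral is $\asymp1$ for large $T$, and the number of sign changes of $u$ on $\ell([a,b])$ tends to infinity.
\end{corollary}

The proof rests on a result about the correlation of $u$ with its translates. Let $\omega_t(z,z')$ be the spherical function of eigenvalue $1/4+t^2$, and for $\Psi\in\Cc(\HH)$ put
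\[
\cC_u(g;\Psi)=\int_\HH\Psi(z)u(z)u(gz)\dd\mu(z),\qquad
\Omega_t(g;\Psi)=\int_\HH\Psi(z)\omega_t(z,gz)\dd\mu(z).
\]

\begin{theorem}\label{thm:correlation}
Assume GRH and RC. Uniformly for $g$ in a fixed compact subset of $\PGL_2(\RR)$ and $\Psi$ supported in a fixed compact set,
\[
\cC_u(g;\Psi)=\frac3\pi\Phi_u(\gamma_0)\,\Omega_T(\gamma_0^{-1}g;\Psi)+O\bigl(\|\Psi\|_{C^{10}}(\log T)^{-1/50}\bigr).
\]
Here $\gamma_0$ is the approximant of $g$, and the main term is omitted if there is none. In particular, $\cC_u(g;\Psi)\to0$ for fixed $\Psi$ and every fixed $g\notin\PGL_2(\QQ)$.
\end{theorem}

\paragraph{\textbf{Outline of proof.}}
We decompose the restriction according to its frequency $\tau$ along $\ell$. Away from $|\tau|=T$, a Rellich identity of the kind used in \cite{CTZ,JJ} expresses the restricted mass through $\cC_u(g;\Psi)$ with $g$ close to $1$ or to $R_\ell$. These correlations give the main term.

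Near $|\tau|=T$ only an upper bound is needed. Effective QUE covers $T-|\tau|\ge T^{1-\alpha}$, and GLH for twists of $u$ covers the rest. For the imaginary axis, this is the division into short and long shifts made by Sun and Zhang \cite{SZ}; see also \cite{Young16}. A general geodesic carries no $L$-functions, so we transfer the bound from a nearby closed or cuspidal geodesic supplied by Dirichlet's theorem.

For Theorem~\ref{thm:correlation}, the Rankin--Selberg functional equation turns $\cC_u(g;\Psi)$ into a sum of $\lambda_u(\det\gamma)$ over integral matrices $\gamma$ near the line $\RR g$. Nelson obtained formulas of this kind for holomorphic forms by the theta correspondence \cite{Nelson15}, and he reduced mass equidistribution, which is the case $g=1$, to sums of Hecke eigenvalues over quadratic polynomials \cite{Nelson20}. The multiples of $\gamma_0$ are summed exactly. The other matrices are covered by long arithmetic progressions and bounded in absolute value by a sieve, following Holowinsky \cite{Holowinsky} and Young \cite{Young18}. This last step is where RC and the full strength of GRH are needed.

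\section{Preliminaries}\label{sec:prelim}

\subsection{Hecke--Maass forms}
By GRH we mean the Riemann hypothesis for the standard and Rankin--Selberg $L$-functions of unitary cuspidal representations of $\mathrm{GL}_n$ over $\QQ$. By RC we mean that $|\lambda_\phi(n)|\le d(n)$ for all Hecke--Maass cusp forms $\phi$ on $X$, where $d$ is the divisor function. \emph{Both are assumed from now on.} They imply GLH for every $L$-function below \cite[Section~5.7]{IK}, and RC gives $\Phi_u(\gamma)\ll q(\gamma)^{-1/3}$.

We take $T$ large and write $\cL=\log T$ and $L_u=L(1,\sym^2u)$. Implied constants may depend on $\eps$, on $\psi$ and on the fixed compact sets. The letter $C$ denotes an absolute constant that may change from line to line.

The lifts $\sym^2u$ and $\sym^4u$ are automorphic \cite{GJ,Kim}. They are cuspidal by the criteria of \cite{GJ,KS}, because there is no nontrivial Dirichlet character of conductor one. Let $j,k\in\{0,2,4\}$, and let $\chi$ be a real primitive character of conductor $T^{O(1)}$. Using RC for $p\le\cL^3$ and \cite[Theorem~5.15]{IK} for larger $p$, we get
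\begin{equation}\label{eq:primes}
\sum_{p\le x}\frac{\lambda_u(p^j)\lambda_u(p^k)\chi(p)}p=\mathbf 1_{j=k,\ \chi=1}\log\log x+O(\log\log\cL)\qquad(x\ge3).
\end{equation}
In particular $L_u^{\pm1}\ll\cL^\eps$. The sup-norm bound of Iwaniec and Sarnak \cite{IS} and local elliptic regularity give
\begin{equation}\label{eq:sup}
\|\nabla^ku\|_\infty\ll_kT^{k+3/7}.
\end{equation}

Let $\pi\subset L^2(\Gamma\backslash G)$ be the representation generated by $u$, with Haar measure normalized so that $\|u\|=1$. Put $K=\mathrm{PSO}(2)$ and
\[
H=\diag(\tfrac12,-\tfrac12),\qquad E=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad F=\begin{pmatrix}0&0\\1&0\end{pmatrix},\qquad a_s=\exp(sH).
\]
If $\dist(z,z')=r$ and $t\ge1$, then
\begin{equation}\label{eq:spherical}
\omega_t(z,z')=\frac1{2\pi}\int_0^{2\pi}(\cosh r+\sinh r\cos\theta)^{-1/2+\ii t}\dd\theta\ll\min\{1,(t\sinh r)^{-1/2}\}.
\end{equation}
By \cite{CHH}, a matrix coefficient of unit $K$-eigenvectors in a tempered representation is bounded at $g$ by
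\begin{equation}\label{eq:Xi}
\Xi(g)\ll(1+r)e^{-r/2},\qquad r=\dist(\ii,g\ii).
\end{equation}

\subsection{Effective QUE}
Effective QUE in phase space under GLH is worked out in \cite{BHMWW}, following Watson \cite{Watson}. We need uniformity in the $K$-type but only a small saving, and this has a short proof.

\begin{lemma}\label{lem:QUE}
For $g$ in a fixed compact subset of $G$ and $\Psi$ supported in a fixed compact set,
\[
\cC_u(g;\Psi)=\frac3\pi\Omega_T(g;\Psi)+O\bigl(T^{-1/5}(1+Tr(g,1))^6\|\Psi\|_{C^4}\bigr).
\]
\end{lemma}

\begin{proof}
Let $u_k\in\pi$ be a unit vector of weight $2k$, with $u_0=u$. Let $v$ be a unit $K$-eigenvector in a cuspidal representation $\pi'$ of level one. Ichino's formula \cite[Theorem~1.1]{Ichino} says that $|\int uu_k\overline v|^2$ equals a constant times
\[
\frac{L(\frac12,\pi')L(\frac12,\sym^2u\times\pi')}{L_u^2\,L(1,\sym^2\pi')}
\]
times the integral over $\PGL_2(\RR)$ of the product of the matrix coefficients of $u$, $u_k$ and $\overline v$. All three representations are tempered. By \eqref{eq:spherical} and \eqref{eq:Xi}, that integral is
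\[
\ll\int_0^\infty(T\sinh r)^{-1/2}(1+r)^2e^{-r}\sinh r\dd r\ll T^{-1/2}.
\]
Hence GLH gives $\int uu_k\overline v\ll T^{-1/4+\eps}(1+|\lambda'|)^\eps$ uniformly in $k$, where $\lambda'$ is the Casimir eigenvalue of $\pi'$. For unitary Eisenstein series, the same bound follows by unfolding and \cite[Lemma~3.4.2]{MV}, which identifies the square of the local Rankin--Selberg integral with the same integral of matrix coefficients. Now expand $uu_k$ spectrally and apply the Casimir operator twice to the test function. Cauchy--Schwarz and Weyl's law give
\begin{equation}\label{eq:weight-k}
\int_G\Psi_kuu_k=\mathbf 1_{k=0}\frac3\pi\int_G\Psi_k+O(T^{-1/5}\|\Psi_k\|_{C^4})
\end{equation}
for $\Psi_k$ supported in a fixed compact subset of $G$.

We have $u(gx\ii)=\sum_kc_k(x^{-1}gx)u_k(x)$, where $c_k(h)=\langle\pi(h)u,u_k\rangle$. In the induced model, $c_k(h)$ is, up to a constant of modulus one, the $k$th Fourier coefficient of $\mathrm k\mapsto\Ima(\mathrm kh\ii)^{1/2+\ii T}$ on $K$. All derivatives of $\log\Ima(\mathrm kx^{-1}gx\ii)$ in $(\mathrm k,x)$ are $O(r(g,1))$. After two integrations by parts on $K$, the function $\Psi_k(x)=\Psi(x\ii)c_k(x^{-1}gx)$ is seen to satisfy
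\[
\|\Psi_k\|_{C^4}\ll(1+k^2)^{-1}(1+Tr(g,1))^6\|\Psi\|_{C^4}.
\]
Since $c_0(x^{-1}gx)=\omega_T(x\ii,gx\ii)$, summing \eqref{eq:weight-k} over $k$ proves the lemma.
\end{proof}

\section{Spherical integrals}

We need two facts about $\Omega_t(h;\Psi)$: it decays as $h$ leaves the identity, and it is a Bessel integral when $\Psi$ concentrates on $\ell$.

\subsection{Decay}

\begin{lemma}\label{lem:kernel}
Let $h$ lie in a fixed compact subset of $G$, let $r=r(h,1)$, and let $\Psi$ be supported in a fixed compact set. Then
\begin{equation}\label{eq:Omega-bound}
\Omega_t(h;\Psi)\ll(1+tr)^{-1/2}\|\Psi\|_\infty\qquad(t\ge1).
\end{equation}
Suppose that $0<\Delta\le2T$, that $W$ is supported in $[T/2,2T]\cap[T-2\Delta,T+2\Delta]$, and that $W^{(k)}\ll_k\Delta^{-k}$. Then
\[
\int W(t)\Omega_t(h;\Psi)\,t\dd t\ll T\Delta(1+Tr)^{-1/4}(1+\Delta r)^{-5}\|\Psi\|_{C^{10}}.
\]
\end{lemma}

\begin{proof}
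We have $2\sinh(\frac12\dist(z,hz))=|P(z)|/\Ima z$, where $P(z)=h_{21}z^2+(h_{22}-h_{11})z-h_{12}$ has norm $\gg r$. The integral of $|P|^{-1/2}$ over a compact set is $O(r^{-1/2})$, so \eqref{eq:spherical} gives \eqref{eq:Omega-bound}.

Next,
\[
\Omega_t(h;\Psi)=\int_G\Psi(x\ii)e^{(1/2+\ii t)\varphi(x)}\dd x,\qquad
\varphi(x)=-\log(c^2+d^2),\quad x^{-1}hx=\begin{pmatrix}a&b\\c&d\end{pmatrix}.
\]
The function $\varphi$ and all its derivatives are $O(r)$. The derivatives of $c^2+d^2$ along $H$, $E$ and $F$ are $2c^2$, $2cd$ and $2c(d-a)-2bd$. Suppose that $|\varphi|+|\nabla\varphi|=\varsigma$ is small. Then $c\ll|c^3|+|cd^2|\ll\varsigma$, and in turn $d=\pm1+O(\varsigma)$, $b\ll\varsigma$ and $a=d+O(\varsigma)$. Hence $|\varphi|+|\nabla\varphi|\gg r$ everywhere.

Split the $x$-integral by a smooth function of $\varphi/r$ into a part where $|\nabla\varphi|\gg r$ and a part where $|\varphi|\gg r$. Integrate by parts ten times, in $x$ on the first part and in $t$ on the second. This gives the bound $T\Delta(1+\Delta r)^{-10}\|\Psi\|_{C^{10}}$. Take the geometric mean with the bound coming from \eqref{eq:Omega-bound}.
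\end{proof}

\subsection{Bessel approximation}
From now on $\psi\in\Cc(\RR)$ is real, and we work with the weight $\psi^2$. We use the coordinates
\[
z=g_\ell(\ii e^{s+\ii\theta}),\qquad|\theta|<\pi/2,\qquad\dd\mu=\sec^2\theta\dd s\dd\theta.
\]
The reflection $R=R_\ell$ sends $\theta$ to $-\theta$, and $A_\sigma=g_\ell a_{\sigma/T}g_\ell^{-1}$ sends $s$ to $s+\sigma/T$. Fix an even nonnegative $\eta\in\Cc((-1,1))$ of integral one. For $T^{-1/30}\le\kappa\le1/4$, put
\[
\eta_\kappa(\theta)=\kappa^{-1}\eta(\theta/\kappa),\qquad\Psi_\kappa(z)=\psi(s)^2\eta_\kappa(\theta)\cos^2\theta.
\]

\begin{lemma}\label{lem:Bessel}
Let $Y=y_1E+y_2F$, with $y_1,y_2,\sigma\ll T^{1/4}$, and put $\varrho(s)=y_1e^{-s}+y_2e^s$. For $h=g_\ell e^{Y/T}g_\ell^{-1}A_\sigma$,
\[
\Omega_T(h;\Psi_\kappa)=\int_\RR\psi(s)^2J_0\bigl(\sqrt{\sigma^2+\varrho(s)^2}\bigr)\dd s+O\bigl((1+|\sigma|)\kappa^{1/4}\bigr).
\]
\end{lemma}

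\begin{proof}
The vector field of $Y+\sigma H$ on $\HH$ is $y_1+\sigma z-y_2z^2$. On the support of $\Psi_\kappa$ we therefore have
\begin{equation}\label{eq:displacement}
T\dist(z,hz)=|\sigma-\ii\varrho(s+\ii\theta)|\sec\theta+O(T^{-1/2}).
\end{equation}
By \eqref{eq:spherical}, $\omega_T(z,hz)=J_0(|\sigma-\ii\varrho(s+\ii\theta)|\sec\theta)+O(T^{-1/2})$. If $\|Y\|\le\kappa^{-1/2}$, the argument of $J_0$ is $\sqrt{\sigma^2+\varrho(s)^2}+O((1+|\sigma|)\kappa^{1/2})$, and the claim follows. If $\|Y\|>\kappa^{-1/2}$, both arguments are at least $|\varrho(s)|$. Both integrals are then $\ll\int\psi^2|\varrho|^{-1/2}\dd s\ll\kappa^{1/4}$, because $|\varrho|+|\varrho'|\asymp\|Y\|$.
\end{proof}

We shall also use the classical formula
\begin{equation}\label{eq:J0}
J_0\bigl(\sqrt{\sigma^2+\varrho^2}\bigr)=\int_{-1}^1e^{\ii\sigma\xi}\cos\bigl(\varrho\sqrt{1-\xi^2}\bigr)\frac{\dd\xi}{\pi\sqrt{1-\xi^2}}.
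\end{equation}

\section{Decomposition of the restriction integral}

Write $u_\ell(s)=u(\ell(s))$ and $\widehat f(\tau)=\int f(s)e^{-\ii\tau s}\dd s$. Define a positive measure $\nu$ on $\RR$ by
\[
\nu(b)=\frac1{2\pi}\int_\RR b(\tau/T)\,|\widehat{\psi u_\ell}(\tau)|^2\dd\tau.
\]
Its total mass is $\int\psi^2u_\ell^2\dd s$. We divide the line into the bulk $|\xi|\le1-2\delta$, the intermediate range $1-2\delta\le|\xi|\le1-T^{-\alpha}$, and the tangential range $|\xi|\ge1-T^{-\alpha}$.

\subsection{The Rellich identity}
We write $b\in\cS(\delta)$ if $b$ is smooth, supported in $|\xi|\le1-\delta$, and satisfies $b^{(k)}\ll_k\delta^{-k}$. Define $\check b$ and $\sT_b$ by
\[
b(\xi)=\int\check b(\sigma)e^{\ii\sigma\xi}\dd\sigma,\qquad\sT_bf=\int\check b(\sigma)\,f\circ A_\sigma\dd\sigma.
\]
Then $\int|\check b(\sigma)|(1+|\sigma|)^k\dd\sigma\ll_k\delta^{-k-2}$. Let $U=\frac12(u+u\circ R)$.

\begin{lemma}\label{lem:Rellich}
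For $b\in\cS(\delta)$,
\begin{align}
\nu(b)&=2\iint\psi^2\eta_\kappa\,U\,\sT_bU\dd s\dd\theta+O(\delta^{-C}\kappa^{1/2})\label{eq:Rellich1}\\
&=\int\check b(\sigma)\bigl\{\cC_u(A_\sigma;\Psi_\kappa)+\cC_u(RA_\sigma;\Psi_\kappa)\bigr\}\dd\sigma+O(\delta^{-C}\kappa^{1/2}).\label{eq:Rellich2}
\end{align}
\end{lemma}

\begin{proof}
The two main terms are equal, because $\eta_\kappa$ and $\sT_bU$ are even in $\theta$.

Put $\lambda=1/4+T^2$ and $P=\lambda\sec^2\theta+\partial_s^2$. Let $b_1(\xi)=b(\xi)/(\lambda T^{-2}-\xi^2)$ and $\widetilde U=\sT_{b_1}U$. Both $U$ and $\widetilde U$ solve $\partial_\theta^2f=-Pf$, and
\begin{equation}\label{eq:PU}
P\widetilde U=T^2\sT_bU+\lambda\tan^2\theta\,\widetilde U.
\end{equation}
Define
\[
\mathcal F(\theta)=\int\psi^2\bigl(U_\theta\widetilde U_\theta+U\,P\widetilde U\bigr)\dd s,\qquad
\mathcal G(\theta)=\int\psi^2U\widetilde U_\theta\dd s.
\]
The differential equation and integration by parts in $s$ give
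\begin{align*}
\mathcal F&=\mathcal G'+2\int\psi^2U\,P\widetilde U\dd s,\\
\mathcal F'&=\int\Bigl\{\bigl(2(\psi^2)'U_s+(\psi^2)''U\bigr)\widetilde U_\theta+\lambda(\sec^2\theta)'\psi^2U\widetilde U\Bigr\}\dd s.
\end{align*}

On a fixed compact set, $U\circ A_\sigma$ and $T^{-1}\nabla(U\circ A_\sigma)$ have $L^2$ norm $O(1+|\sigma|)$. This follows from \eqref{eq:normalization} for $|\sigma|\le T$ and from \eqref{eq:sup} for $|\sigma|>T$. Thus $\widetilde U$ and $T^{-1}\nabla\widetilde U$ have local $L^2$ norm $O(\delta^{-C})$. Lemma~\ref{lem:QUE} with $g=1$ shows that $U^2$ has integral $O(\kappa+T^{-1/5}\kappa^{-4})=O(\kappa)$ over a bounded part of the strip $|\theta|\le2\kappa$. By Caccioppoli's inequality, the same bound holds for $T^{-2}|\nabla U|^2$ on $|\theta|\le\kappa$. Cauchy--Schwarz now gives
\[
\int_{-\kappa}^\kappa|\mathcal F'|\dd\theta\ll\delta^{-C}\kappa^{1/2}T^2,\qquad
\int|\eta_\kappa'\mathcal G|\dd\theta\ll\delta^{-C}\kappa^{-2}T.
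\]
Average $\mathcal F$ against $\eta_\kappa$ and use \eqref{eq:PU}, noting that $\eta_\kappa\tan^2\theta\ll\kappa$. The result is
\[
T^{-2}\mathcal F(0)=2\iint\psi^2\eta_\kappa\,U\,\sT_bU\dd s\dd\theta+O(\delta^{-C}\kappa^{1/2}).
\]
On $\ell$ we have $U=u$ and $U_\theta=0$. Hence
\[
T^{-2}\mathcal F(0)=\int\check b(\sigma)\int\psi(s)^2u_\ell(s)u_\ell(s+\sigma/T)\dd s\dd\sigma.
\]
Replacing $\psi(s)^2$ by $\psi(s)\psi(s+\sigma/T)$ turns this into $\nu(b)$. By \eqref{eq:sup}, the cost is $O(\delta^{-C}T^{-1/7})$.
\end{proof}

\subsection{Intermediate frequencies}
For an upper bound, positivity lets us discard the reflected term.

\begin{lemma}\label{lem:intermediate}
There is an absolute $\alpha\in(0,1/10)$ such that, for $T^{-\alpha}\le\delta\le1/4$,
\[
\nu\bigl(\{1-2\delta\le|\xi|\le1-T^{-\alpha}\}\bigr)\ll\delta^{1/2}.
\]
\end{lemma}

\begin{proof}
Choose a real even $\beta\in\cS(T^{-\alpha}/2)$ that equals $1$ on this set and vanishes for $|\xi|\le1-3\delta$. Take $b=\beta^2$ and $\kappa=T^{-1/30}$. For $f=u$ and $f=U$, move one factor $\sT_\beta$ across $\psi^2$. By \eqref{eq:sup},
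\[
\iint\psi^2\eta_\kappa\,f\,\sT_bf=\iint\psi^2\eta_\kappa(\sT_\beta f)^2+O(T^{C\alpha-1/7}).
\]
Since $\sT_\beta U$ is the even part of $\sT_\beta u$, the integral on the right is no larger for $U$ than for $u$. Thus \eqref{eq:Rellich1} gives
\[
\nu(b)\le2\int\check b(\sigma)\cC_u(A_\sigma;\Psi_\kappa)\dd\sigma+O(T^{C\alpha-1/60}).
\]
The range $|\sigma|>T^{1/4}$ contributes $O(T^{C\alpha-1/7})$. In the remaining range apply Lemma~\ref{lem:QUE}, with $\|\Psi_\kappa\|_{C^4}\ll T^{1/6}$, and then Lemma~\ref{lem:Bessel} with $Y=0$. By \eqref{eq:J0},
\[
\nu(b)\ll\int_{-1}^1\frac{b(\xi)\dd\xi}{\sqrt{1-\xi^2}}+T^{C\alpha-1/120}.
\]
This is $O(\delta^{1/2})$ if $\alpha$ is small enough.
\end{proof}

\section{Estimation of tangential frequencies}

For a smooth vector $v\in\pi$, put
\[
\cI_v(\tau)=\int_\RR\langle\pi(a_s)v,v\rangle e^{-\ii\tau s}\dd s\ge0.
\]
Then $\int\cI_v\dd\tau=2\pi\|v\|^2$ and $\cI_{Hv}=\tau^2\cI_v$. Replacing $v$ by $\int f(s)\pi(a_s)v\dd s$ multiplies $\cI_v(\tau)$ by $|\widehat f(-\tau)|^2$.

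We first bound the restriction of an arbitrary vector to a closed or cuspidal geodesic. The local integrals are estimated by the decay of matrix coefficients, as in the work of Clozel and Ullmo \cite{CU}.

\begin{lemma}\label{lem:toric}
Let $x\in G$, and suppose that $x(0)$ and $x(\infty)$ are the roots of a primitive integral binary quadratic form of discriminant $D\le T$. Let $v\in\pi$ be smooth, and suppose that its derivatives of order at most two have norm at most $T^{10}$. Then
\[
\int_{-1}^1|v(xa_s)|^2\dd s\ll D^{1/2}T^\eps\|v\|^2+T^{-100}.
\]
\end{lemma}

\begin{proof}
Suppose first that $D=q^2$. After translation by $\Gamma$, the geodesic runs from a reduced fraction $a/q$ to $\infty$. Along it, $v$ has the expansion
\[
\sum_{n\ne0}\frac{\lambda_u(|n|)}{|n|^{1/2}}e^{2\pi\ii na/q}W_v(ny),\qquad
\cI_v(\tau)\asymp L_u\sum_\pm\Bigl|\int_0^\infty W_v(\pm y)y^{-\ii\tau}\frac{\dd y}y\Bigr|^2,
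\]
where $W_v$ is its image in the Kirillov model. Expand the additive character in Dirichlet characters. The Gauss sums are at most $q^{1/2}$, so by GLH the continuation of $\sum_{n\ge1}\lambda_u(n)e^{\pm2\pi\ii na/q}n^{-w}$ is $O(q^{1/2}(T+|w|)^\eps)$ on $\Rea w=1/2$. Plancherel's theorem gives
\[
\int_\RR|v(xa_s)|^2\dd s\ll qT^\eps\int(1+|\tau|)^\eps\cI_v(\tau)\dd\tau.
\]
The range $|\tau|>T^{200}$ is negligible since $\cI_{Hv}=\tau^2\cI_v$. This proves the claim.

Now suppose that $D$ is not a square. Let $\mathbf T\subset\PGL_2$ be the torus fixing the two roots, and let $K_p=\mathbf T(\QQ_p)\cap\PGL_2(\ZZ_p)$. Give $K_p$ measure one, and give each of the two components of $\mathbf T(\RR)$ the measure $\dd s$. The group
\[
\mathcal Y=\mathbf T(\QQ)\backslash\mathbf T(\mathbb A)/\textstyle\prod_pK_p
\]
is a union of $\mathcal V/l$ circles of length $l\gg1$, and $\mathcal V\ll D^{1/2+\eps}$ by the class number formula. For a character $\chi$ of $\mathcal Y$, Waldspurger's formula \cite{Waldspurger}, with measures as in \cite{II}, gives
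\begin{equation}\label{eq:Waldspurger}
\frac1{\mathcal V}\Bigl|\int_{\mathcal Y}v(tx)\overline{\chi(t)}\dd t\Bigr|^2
\ll D^\eps\frac{|L(\frac12,u\times\theta_\chi)|}{L(1,\chi_D)L_u}\,I_\infty(\chi)\prod_{p\mid2D}|I_p(\chi)|.
\end{equation}
Here $\theta_\chi$ is the automorphic induction of $\chi$. The factors $I_\infty(\chi)$ and $I_p(\chi)$ are the integrals over the local torus of $\overline\chi$ against the matrix coefficient of $\pi(x)v$ and of the unit spherical vector, respectively.

In the tree of $\PGL_2(\QQ_p)$, the torus preserves a line, a vertex or an edge at distance $k\le\operatorname{ord}_pD$ from the base vertex. The orbit of the base vertex therefore has $O(p^{\min(k,j/2)})$ points at distance $j$ from it. By RC, the spherical function at distance $j$ is at most $(j+1)p^{-j/2}$. Hence $I_p(\chi)\ll(k+1)^2$, and the product in \eqref{eq:Waldspurger} is $O(D^\eps)$.

On the identity component of $\mathbf T(\RR)$ we have $\chi=e^{\ii\tau s}$ with $\tau\in\frac{2\pi}l\ZZ$, and each such $\tau$ comes from $\mathcal V/l$ characters. The two extensions of $e^{\ii\tau s}$ to $\mathbf T(\RR)$ have nonnegative local integrals with sum $2\cI_v(\tau)$. Parseval's identity and GLH thus give
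\[
\int_{-1}^1|v(xa_s)|^2\dd s\ll\int_{\mathcal Y}|v(tx)|^2\dd t
\ll T^\eps\frac{\mathcal V}l\sum_{\tau\in\frac{2\pi}l\ZZ}(1+|\tau|)^\eps\cI_v(\tau).
\]
Expanding $v$ in $K$-types and using \eqref{eq:Xi}, we have $\langle\pi(a_s)v,v\rangle\ll\min\{\|v\|^2,T^{20}e^{-|s|/3}\}$. By Poisson summation,
\[
\frac1l\sum_\tau\cI_v(\tau)=\sum_{j\in\ZZ}\langle\pi(a_{jl})v,v\rangle\ll\cL\|v\|^2+T^{-200}.
\]
The same estimate for $Hv$ disposes of $|\tau|>T^{200}$, and the lemma follows.
\end{proof}

\begin{proposition}\label{prop:tangential}
We have $\nu(\{|\xi|\ge1-T^{-\alpha}\})\ll T^{-\alpha/7}$.
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $\tau\ge T-T^{1-\alpha}$. Cover this range by $I_1=[T-1,\infty)$ and the intervals $I_\Lambda=[T-\Lambda,T-\Lambda/2]$, with $2\le\Lambda\le2T^{1-\alpha}$ dyadic. Let $f_0\in L^2(I_\Lambda)$ have norm one, and put
\[
f=\psi\widehat{f_0},\qquad v=\int f(s)\pi(a_s)u\dd s.
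\]
Then $v(g_\ell)=\int f_0\,\widehat{\psi u_\ell}\dd\tau$. By duality, it suffices to show that $|v(g_\ell)|^2\ll T^{-\alpha/6+\eps}$.

In the unitary Kirillov model, $u$ is $c_T|y|^{1/2}K_{\ii T}(2\pi|y|)$ up to sign, with $c_T^2\asymp\cosh\pi T$, and $E$ acts as multiplication by $2\pi\ii y$. Taking Mellin transforms and using Stirling's formula, we find for $j=0,1$ that
\[
\cI_{E^ju}(\tau)\asymp\cosh(\pi T)\prod_\pm\Bigl|\Gamma\Bigl(\frac{\frac12+j+\ii\tau\pm\ii T}2\Bigr)\Bigr|^2
\asymp e^{-\pi\max(0,|\tau|-T)}\prod_\pm(1+|\tau\pm T|)^{j-1/2}.
\]
Put $\mathcal N=(T\Lambda)^{1/2}$. For $\tau'\in I_\Lambda$ and all real $\tau$, it follows that
\[
\mathcal N\cI_u(\tau)+\mathcal N\Lambda^{-2}(\tau-T)^2\cI_u(\tau)+\mathcal N^{-1}\cI_{Eu}(\tau)\ll(1+|\tau-\tau'|)^C.
\]
Since $Fu=Eu$, the vectors $Ev$ and $Fv$ equal $\int f(s)e^{\mp s}\pi(a_s)Eu\dd s$. If $f_1$ is one of $f$ and $fe^{\pm s}$, then Cauchy--Schwarz gives, for every $A$,
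\[
|\widehat{f_1}(-\tau)|^2\ll_A\int|f_0(\tau')|^2(1+|\tau-\tau'|)^{-A}\dd\tau'.
\]
We conclude that
\begin{equation}\label{eq:localized}
\|v\|\ll\mathcal N^{-1/2},\qquad\|(H-\ii T)v\|\ll\Lambda\mathcal N^{-1/2},\qquad\|Ev\|+\|Fv\|\ll\mathcal N^{1/2}.
\end{equation}

Let $Q=T^{\alpha/3}$. By Dirichlet's theorem in the three-dimensional space of traceless matrices, some nonzero integral traceless matrix of norm $h\ll Q$ lies within $O(Q^{-1/2})$ of the line $\RR g_\ell Hg_\ell^{-1}$. It is a multiple of $xHx^{-1}$, where
\[
x=g_\ell y,\qquad r(y,1)\ll h^{-1}Q^{-1/2}.
\]
Lemma~\ref{lem:toric} applies to $x$ with $D\ll h^2$. Write $yHy^{-1}=c_0H+c_1E+c_2F$, so that $c_0\ll1$ and $c_1,c_2\ll h^{-1}Q^{-1/2}$. Put $v_1=\pi(y^{-1})v$ and $v_2=(H-\ii c_0T)v_1$. Then $v_1(x)=v(g_\ell)$, and \eqref{eq:localized} gives
\[
\|v_1\|\ll\mathcal N^{-1/2},\qquad\|v_2\|\ll\Lambda\mathcal N^{-1/2}+h^{-1}Q^{-1/2}\mathcal N^{1/2}.
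\]
The derivatives of $v_1$ and $v_2$ of order at most two have norm $O(T^3)$.

The function $\phi(s)=e^{-\ii c_0Ts}v_1(xa_s)$ satisfies $|\phi'(s)|=|v_2(xa_s)|$. Apply the inequality $|\phi(0)|^2\ll\|\phi\|_2(\|\phi\|_2+\|\phi'\|_2)$ on $[-1,1]$, and then Lemma~\ref{lem:toric}. This yields
\[
|v(g_\ell)|^2\ll hT^\eps\bigl(\Lambda\mathcal N^{-1}+h^{-1}Q^{-1/2}\bigr)
\ll T^\eps\bigl(QT^{-\alpha/2}+Q^{-1/2}\bigr)\ll T^{-\alpha/6+\eps}.\qedhere
\]
\end{proof}

\section{Reduction of the correlation}

In this section and the next, $g$ lies in a fixed compact subset of $G$ and $\|\Psi\|_{C^{10}}\le1$. Set
\[
Z=\cL^{1/90},\qquad N=(TZ)^2.
\]

\subsection{The weights}
The function $\mathcal H(s)=\zeta(2s)(2s-1)e^{s(s-1)}$ is entire, decays rapidly in vertical strips, and has $\mathcal H(0)=1/2$.

Let $\phi$ be a Hecke--Maass cusp form or a unitary Eisenstein series on $X$, with spectral parameter $t\ge0$. The function $L(s,u\times\phi)=\zeta(2s)\sum\lambda_u(n)\lambda_\phi(n)n^{-s}$ is entire unless $\phi=u$. In that case its only pole is at $s=1$, with residue $L_u$. The root number is $1$, and the functional equation reads
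\begin{gather*}
L(1-s,u\times\phi)=\mathcal X(s,T-t)\mathcal X(s,T+t)L(s,u\times\phi),\\
\mathcal X(s,x)=2(2\pi)^{-2s}\Gamma(s+\ii x)\Gamma(s-\ii x)(\cosh\pi x+\epsilon_u\epsilon_\phi\cos\pi s).
\end{gather*}
Integrate $L(s,u\times\phi)(2s-1)e^{s(s-1)}N^{s-1}$ along $\Rea s=2$, move to $\Rea s=-1$, and apply the functional equation. We obtain
\begin{equation}\label{eq:detector}
L_u\mathbf 1_{\phi=u}=\sum_{n\ge1}\frac{\lambda_u(n)\lambda_\phi(n)}{2\pi\ii}\int_{(2)}\frac{\mathcal H(s)}{n^s}\Bigl\{N^{s-1}+\frac{\mathcal X(s,T-t)\mathcal X(s,T+t)}{N^s}\Bigr\}\dd s.
\end{equation}

For $\Rea s=2$ and $|x|\ge1$, Stirling's formula gives
\begin{equation}\label{eq:Stirling}
\mathcal X(s,x)=\Bigl(\frac{|x|}{2\pi}\Bigr)^{2s-1}\sum_{j=0}^2p_j(s)x^{-2j}+O(|s|^C|x|^{-3}),
\end{equation}
where $p_0=1$ and the polynomials $p_j$ do not depend on the parities. For $|x|\le1$ we have $\mathcal X(s,x)\ll|s|^C$. Put
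\[
V_{jk}(v)=\frac1{2\pi\ii}\int_{(2)}\mathcal H(s)p_j(s)p_k(s)v^{-s}\dd s.
\]
These functions and their derivatives decay faster than any power at both $0$ and $\infty$. Fix $w\in\Cc((1/2,2))$ equal to $1$ near $1$. With $y=|T^2-t^2|/(4\pi^2)$, define
\begin{equation}\label{eq:Wn}
W_n(t)=w(t/T)\biggl\{\frac{V_{00}(n/N)}N+\frac1y\sum_{j,k=0}^2\frac{V_{jk}(nN/y^2)}{(T-t)^{2j}(T+t)^{2k}}\biggr\}.
\end{equation}
For an integral matrix $\gamma$ of determinant $n>0$, put
\[
\mathcal J(\gamma)=\frac1{2\pi}\int_0^\infty W_n(t)\,\Omega_t(\gamma^{-1}g;\Psi)\,t\dd t.
\]
Let $\mathcal M$ be the set of such matrices, up to sign, with $r(g,\gamma)\le r_0$. The constant $r_0$ is taken large in terms of the compact sets.

\begin{proposition}\label{prop:reduction}
Writing $n=\det\gamma$, we have
\[
L_u\cC_u(g;\Psi)=\sum_{\gamma\in\mathcal M}\frac{\lambda_u(n)}{\sqrt n}\mathcal J(\gamma)+O(Z^{-4}).
\]
For $\gamma\in\mathcal M$ and $r=r(g,\gamma)$,
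\begin{equation}\label{eq:J-bound}
\mathcal J(\gamma)\ll(1+Tr)^{-1/4}\Bigl(1+\frac{r\sqrt n}Z\Bigr)^{-5}\Bigl(1+\frac{\sqrt n}{TZ}\Bigr)^{-5}.
\end{equation}
\end{proposition}

\begin{proof}
Split the second term of \eqref{eq:Wn} smoothly into pieces $W_{n,\Delta}$ with $|t-T|\asymp\Delta$, where $\Delta\le2T$ runs over all integral powers of $2$. For all $k$ and $A$,
\begin{equation}\label{eq:pieces}
W_{n,\Delta}^{(k)}\ll_{k,A}\frac{\Delta^{-k}}{T\Delta}\min\Bigl(\frac{Z\sqrt n}\Delta,\frac\Delta{Z\sqrt n}\Bigr)^A.
\end{equation}
By Lemma~\ref{lem:kernel}, these pieces contribute to $\mathcal J(\gamma)$ a total of
\[
\ll(1+Tr)^{-1/4}(1+Zr\sqrt n)^{-5}(1+Z\sqrt n/T)^{-5}.
\]
The first term of \eqref{eq:Wn} contributes $O((1+Tr)^{-21/4}(1+\sqrt n/(TZ))^{-10})$, by the same lemma with $\Delta=T$. Both bounds imply \eqref{eq:J-bound}.

For $t\ge0$ put $\mathcal E_n(t)=T^{-1}Z^{-4}n^{-2}(1+|t-T|)^{-3}$. Multiply \eqref{eq:detector} by $w(t/T)$. If $|t-T|\ge1$, the weight of the $n$th term becomes $W_n(t)+O(\mathcal E_n(t))$, by \eqref{eq:Stirling}. If $|t-T|\le1$, both that weight and $W_n(t)$ are $O(\mathcal E_n(t))$.

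The pre-trace formula requires a holomorphic test function. Fix an even $\Theta$ with $\widehat\Theta\in\Cc(\RR)$ and $\widehat\Theta=1$ near $0$. Let $W_n^\sharp$ be the convolution of $\Theta$ with the even extension of $W_n$. Then
\begin{equation}\label{eq:sharp}
W_n^\sharp(t)=W_n(t)+O(\mathcal E_n(t))\quad(t\ge0),\qquad W_n^\sharp(\ii/2)\ll T^{-10}n^{-4}.
\end{equation}
Indeed, the higher moments of $\Theta$ vanish, so Taylor's formula handles the first term of \eqref{eq:Wn} and the pieces with $\Delta\ge1$. The pieces with $\Delta<1$ are small by \eqref{eq:pieces}. The bound at $\ii/2$ holds because $\Theta$ decays rapidly on horizontal lines and $\|W_n\|_1\ll T^{10}n^{-4}$. Consequently
\begin{equation}\label{eq:detector2}
\sum_n\lambda_u(n)\lambda_\phi(n)W_n^\sharp(t)=L_u\mathbf 1_{\phi=u}+O\bigl(T^{-1}Z^{-4}(1+|t-T|)^{-3}\bigr),
\end{equation}
and for the constant function $\phi$ the sum is $O(T^{-10})$.

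The pre-trace formula \cite[Theorem~7.4]{Iwaniec}, composed with the $n$th Hecke operator, states that
\begin{gather*}
\sum_\phi W_n^\sharp(t_\phi)\lambda_\phi(n)\phi(z)\overline{\phi(z')}=\frac1{\sqrt n}\sum_{\substack{\gamma\in M_2(\ZZ)/\pm1\\\det\gamma=n}}k_n(\gamma z,z'),\\
k_n(z,z')=\frac1{2\pi}\int_0^\infty W_n^\sharp(t)\omega_t(z,z')\,t\tanh(\pi t)\dd t.
\end{gather*}
The left side includes the continuous spectrum, and $k_n$ vanishes beyond a fixed distance. Put $z'=gz$, multiply by $\lambda_u(n)\Psi(z)$, integrate over $z$, and sum over $n$. By \eqref{eq:detector2} and the local Weyl bound $\sum_{|t_\phi-t|\le1}|\phi(z)|^2\ll1+t$, the left side becomes $L_u\cC_u(g;\Psi)+O(Z^{-4})$.

On the right only $\gamma\in\mathcal M$ occur, and $O(n^{1+\eps})$ of them have determinant $n$. Since $\int\mathcal E_n(t)t\dd t\ll Z^{-4}n^{-2}$, replacing $W_n^\sharp(t)\tanh\pi t$ by $W_n(t)$ costs $O(Z^{-4})$.
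\end{proof}

\subsection{The main term}
Let $\gamma_*$ be the primitive integral matrix with
\begin{equation}\label{eq:gamma-star}
0<\det\gamma_*\le\cL^{30},\qquad r(g,\gamma_*)\le T^{-3/4},
\end{equation}
if there is one. It is unique up to sign.

\begin{lemma}\label{lem:main-term}
The multiples of $\gamma_*$ contribute
\[
\frac3\pi L_u\Phi_u(\gamma_*)\,\Omega_T(\gamma_*^{-1}g;\Psi)+O(Z^{-2})
\]
to the sum in Proposition~\ref{prop:reduction}.
\end{lemma}

\begin{proof}
Put $q=\det\gamma_*$ and $\Omega(t)=\Omega_t(\gamma_*^{-1}g;\Psi)$. The Hecke relations give
\[
\mathcal D(s):=\sum_{m\ge1}\frac{\lambda_u(qm^2)}{(qm^2)^{1/2+s}}
=\frac{L(1+2s,\sym^2u)}{q^{1/2+s}\zeta(2+4s)}\prod_{p^a\Vert q}\frac{\lambda_u(p^a)-\lambda_u(p^{a-2})p^{-1-2s}}{1+p^{-1-2s}}.
\]
In particular $\mathcal D(0)=6\pi^{-2}L_u\Phi_u(\gamma_*)$. Let
\[
S_{jk}(v)=\frac1{2\pi\ii}\int_{(2)}\mathcal H(s)p_j(s)p_k(s)\mathcal D(s)v^{2s}\dd s.
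\]
Moving the contour to real parts $5/2$, $1/2$ and $-1/8$, and using GLH on the last line, gives
\[
S_{jk}(v)\ll\min\{v^5,\ v,\ T^\eps v^{-1/4}\}.
\]
The contribution to be evaluated is
\[
\frac1{2\pi}\int_0^\infty w(t/T)\biggl\{\frac{S_{00}(\sqrt N)}N+\frac1y\sum_{j,k}\frac{S_{jk}(y/\sqrt N)}{(T-t)^{2j}(T+t)^{2k}}\biggr\}\Omega(t)\,t\dd t.
\]
The first term in braces gives $O(T^{-1/5})$. With $\Delta=|t-T|$ we have $y/\sqrt N\asymp\Delta/Z$, so the terms with $(j,k)\ne(0,0)$ give
\[
\ll\int_0^\infty(\Delta^{-2}+\Delta^{-4})\min\{(\Delta/Z)^5,\Delta/Z\}\frac{\dd\Delta}\Delta\ll Z^{-2}.
\]
In the remaining term, the range $\Delta>T^{1/2}$ gives $O(T^{-1/9})$. For $\Delta\le T^{1/2}$ we have $\Omega(t)=\Omega(T)+O(T^{-1/4})$, by \eqref{eq:spherical} and \eqref{eq:gamma-star}. On each side of $t=T$ we have $t\dd t=2\pi^2|\mathrm dy|$. Up to $O(T^{-1/9})$, this term is therefore
\[
2\pi\Omega(T)\int_0^\infty S_{00}(v)\frac{\dd v}v=\pi\Omega(T)\mathcal H(0)\mathcal D(0)=\frac3\pi L_u\Phi_u(\gamma_*)\Omega(T).\qedhere
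\]
\end{proof}

\section{Estimation of the matrix sum}

We extend $\lambda_u$, $d$ and other multiplicative functions to even functions on $\ZZ$ that vanish at $0$. The content of an integral polynomial is the greatest common divisor of its coefficients.

\subsection{Quadratic polynomials}
We use the following case of Henriot's uniform Nair--Tenenbaum bound \cite[Corollary~2 and the erratum]{Henriot}. Let $P\in\ZZ[x]$ be primitive of degree $1$ or $2$, with leading coefficient $a$ and discriminant $D\ne0$. Let $\rho_P(p)$ be its number of roots modulo $p$, and let $f$ be multiplicative with $0\le f\le d^4$. If the coefficients of $P$ are at most $J^A$ and $J$ is large, then
\begin{equation}\label{eq:Henriot}
\sum_{J<j\le2J}f(P(j))\ll_AJ\prod_{p\mid aD}\Bigl(1+\frac1p\Bigr)^C\exp\biggl(\sum_{p\le J}\frac{\rho_P(p)(f(p)-1)}p\biggr).
\end{equation}
By translation, the same bound holds for the sum over $|j|\le J$.

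\begin{lemma}\label{lem:quadratic}
Let $P\in\ZZ[x]$ be quadratic, with content $c$ and coefficients at most $T^5$. For $T^{1/11}\le J\le T^3$,
\[
\sum_{|j|\le J}|\lambda_u(P(j))|\ll d(c)J\cL^{-1/18+\eps},\qquad\sum_{|j|\le J}d(P(j))^2\ll d(c)^2J\cL^9.
\]
\end{lemma}

\begin{proof}
Let $f$ be the multiplicative function that agrees with $d$ at powers of primes dividing $c$, and with $|\lambda_u|$ at other prime powers. Then $|\lambda_u(cn)|\le d(c)f(n)$. The primes dividing a nonzero integer of size $T^{O(1)}$ affect \eqref{eq:Henriot} by a factor $O(\cL^\eps)$, so we may ignore them. As in \cite{EMS,Holowinsky}, we use
\begin{equation}\label{eq:majorant}
|x|-1=\frac{x^2-1}2-\frac{(x^2-1)^2}{2(|x|+1)^2}.
\end{equation}

Suppose that $P/c$ has discriminant $D\ne0$. Then $\rho_{P/c}(p)=1+\chi_D(p)$ at the remaining primes. Taking $x=\lambda_u(p)$ in \eqref{eq:majorant} gives
\[
|\lambda_u(p)|-1\le\tfrac12\lambda_u(p^2)-\tfrac1{18}\lambda_u(p^2)^2.
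\]
The first bound now follows from \eqref{eq:primes} and \eqref{eq:Henriot}.

If $D=0$, then $P/c=\pm P_1^2$ with $P_1$ primitive and linear. Apply \eqref{eq:Henriot} to $P_1$ and $n\mapsto f(n^2)$. For $x=\lambda_u(p^2)$ we have $|x|\le3$ and $x^2-1=\lambda_u(p^2)+\lambda_u(p^4)$. By \eqref{eq:primes}, $x^2-1$ has mean $0$ and mean square $2$ over the primes. Thus \eqref{eq:majorant} gives the exponent $-1/16$, which is enough.

The second bound follows in the same way from $d(p)^2=4$ and $d(p^2)^2=9$.
\end{proof}

\subsection{Matrices near a line}
Let
\[
\cB(M,\rho)=\{\gamma\in M_2(\RR):\ \|\gamma\|\le M,\ \dist(\gamma,\RR g)\le\rho\}.
\]
For $M,\rho\ge1$ this set contains $O(M\rho^3)$ integral matrices. The next lemma needs no Diophantine condition on $g$.

\begin{lemma}\label{lem:tube}
For $T^{2/5}\le M\le T^2$ and $1\le\rho\le M^{1/2}$, the sums over integral $\gamma\in\cB(M,\rho)$ satisfy
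\[
\sum_\gamma|\lambda_u(\det\gamma)|\ll M\rho^3\cL^{-1/18+\eps},\qquad\sum_\gamma d(\det\gamma)^2\ll M\rho^3\cL^{9+\eps}.
\]
\end{lemma}

\begin{proof}
Write $\cB=\cB(M,\rho)$. By Minkowski's second theorem \cite[Chapter~VIII]{Cassels}, there are a basis $\gamma_1,\dots,\gamma_4$ of $M_2(\ZZ)$ and numbers $J_1\ge\dots\ge J_4>0$ such that
\[
\cB\subset\Bigl\{\sum x_i\gamma_i:|x_i|\le J_i\Bigr\}\subset C\cB.
\]
Hence $J_1J_2J_3J_4\asymp M\rho^3$ and $M^{1/4}\ll J_1\ll M$. Since $\cB$ contains the unit ball, the coordinate $x_i$ is an integral linear form in the matrix entries with coefficients at most $J_i$. In particular $J_i\ge1$. Also $\dist(\gamma_1,\RR g)\ll\rho/J_1\ll(\rho/M)^{1/4}$, so $\det\gamma_1\ne0$.

Let $c_k=c_k(j_{k+1},\dots,j_4)$ be the content of $\det(\sum j_i\gamma_i)$ as a polynomial in $j_1,\dots,j_k$. Then
\[
1=c_4\mid c_3\mid c_2\mid c_1\mid\det\gamma_1.
\]
Apply Lemma~\ref{lem:quadratic} to the sum over $j_1$, and use $d(c_1)\le\prod_{k\le3}d(c_k/c_{k+1})$. It then suffices to prove, for $k=1,2,3$ and uniformly in the later variables, that
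\begin{equation}\label{eq:content}
\sum_{|j_{k+1}|\le J_{k+1}}d(c_k/c_{k+1})^2\ll J_{k+1}\cL^\eps.
\end{equation}

We first bound $c_k$. The span of $\gamma_1,\dots,\gamma_k$ is defined by at most three integral equations with coefficients at most $J_{k+1}$. By Cramer's rule, it is spanned by integral matrices of norm $O(J_{k+1}^3)$. The determinant does not vanish identically on this space, so it is nonzero at one of these matrices or at a sum of two of them. That value is divisible by $c_k$. Hence $c_k\ll J_{k+1}^6$.

Next, $c_k/c_{k+1}$ is the greatest common divisor of the values at $j_{k+1}$ of some integral polynomials of degree at most two. For each prime $p$, one of these polynomials is nonzero modulo $p$. By Lagrange interpolation, its roots modulo $p^a$ lie in at most two classes modulo $p^{\lceil a/2\rceil}$. Landreau's inequality \cite{Landreau} gives
\[
d(n)^2\ll\sum_{m\mid n,\ m\le n^{1/6}}d(m)^C.
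\]
For $n=c_k/c_{k+1}$, the moduli $m$ are $O(J_{k+1})$ and divide $\det\gamma_1$. The left side of \eqref{eq:content} is therefore
\[
\ll J_{k+1}\prod_{p\mid\det\gamma_1}\Bigl(1+2\sum_{a\ge1}(a+1)^Cp^{-\lceil a/2\rceil}\Bigr)\ll J_{k+1}\cL^\eps.\qedhere
\]
\end{proof}

This saving is too small to be summed over $\cL$ dyadic scales. The following lemma removes all but $O(\log\cL)$ of them.

\begin{lemma}\label{lem:thin}
Let $M\ge T^{2/5}$ and $\rho=\cL^{-30}$. Either $\cB(M,\rho)$ contains $O(M\cL^{-14})$ integral matrices, or all of them are multiples of one primitive matrix of norm at most $\cL^{14}$.
\end{lemma}

\begin{proof}
Put $B=\cL^{14}$. If there are more than $CM/B$ matrices, two of them differ by a matrix of norm at most $B$. Thus some primitive $\gamma'$ with $\|\gamma'\|\le B$ makes an angle $\vartheta$ with $\RR g$, where $\sin\vartheta\le2\rho$.

Project orthogonally along $\gamma'$. The image of $M_2(\ZZ)$ is $B^{-1}$-separated, since $\|\gamma\wedge\gamma'\|\ge1$ for integral $\gamma\notin\ZZ\gamma'$. The image of $\cB(M,\rho)$ lies within $\rho$ of a segment of length $2M\sin\vartheta$ centred at $0$. If $M\sin\vartheta\le1/(2B)$, all our matrices lie in $\ZZ\gamma'$. Otherwise they lie on $O(BM\sin\vartheta)$ lines parallel to $\gamma'$, and each line carries $O(\rho/\sin\vartheta)$ of them. The total is then $O(BM\rho)=O(M/B)$.
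\end{proof}

\begin{proposition}\label{prop:matrix-bound}
We have
\[
\sum_{\gamma\in\mathcal M\setminus\ZZ\gamma_*}\frac{|\lambda_u(n)|}{\sqrt n}|\mathcal J(\gamma)|\ll Z^3\cL^{-1/18+\eps},
\]
where nothing is removed if $\gamma_*$ does not exist.
\end{proposition}

\begin{proof}
For $\gamma\in\mathcal M$ we have $\|\gamma\|\asymp\sqrt n$ and $\dist(\gamma,\RR g)\le r\sqrt n$. Divide the sum into dyadic blocks with $\|\gamma\|\asymp M$ and $\max\{1,\dist(\gamma,\RR g)\}\asymp\rho$, each contained in $\cB(M,\rho)$. By \eqref{eq:J-bound}, a term of such a block is
\[
\ll\frac{|\lambda_u(n)|}M(1+Tr)^{-1/4}(1+\rho/Z)^{-5}\Bigl(1+\frac M{TZ}\Bigr)^{-5}.
\]
By the divisor bound, the blocks with $M>T^2$ or $\rho>T^{1/10}$ contribute $O(T^{-1/6})$. Three ranges of $M$ remain.

\emph{The range $T\cL^{-40}\le M\le T^2$.} Apply Lemma~\ref{lem:tube}. The sum over $\rho$ gives a factor $O(Z^3)$, and the sum over $M$ gives $O(\log\cL)$. The total is $O(Z^3\cL^{-1/18+\eps})$.

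\emph{The range $T^{2/5}\le M<T\cL^{-40}$.} By the same argument, the terms with $Tr>\cL^8$ contribute $O(Z^3\cL^{-2})$ for each $M$. The other terms lie in $\cB(M,\cL^{-30})$. If there is such a term and the second alternative of Lemma~\ref{lem:thin} holds, then its primitive matrix satisfies \eqref{eq:gamma-star}, so the term was removed. Hence there are $O(M\cL^{-14})$ such terms. By Cauchy--Schwarz and Lemma~\ref{lem:tube} with $\rho=1$, they contribute $O(\cL^{-2})$. Summing over $M$ gives $O(Z^3\cL^{-1})$.

\emph{The range $M<T^{2/5}$.} Two nonproportional matrices here satisfy $r(\gamma,\gamma')\gg T^{-4/5}$. So $Tr\gg T^{1/5}$, except possibly for the multiples of one primitive $\gamma'$ with $r(g,\gamma')\le T^{-4/5}$. The terms with $Tr\gg T^{1/5}$ contribute $O(T^{-1/21})$. If $\gamma'$ was not removed, then $q=\det\gamma'>\cL^{30}$, and its multiples contribute
\[
\ll\sum_{m\le T}\frac{d(qm^2)}{m\sqrt q}\ll q^{-1/3}\cL^3\ll\cL^{-7}.\qedhere
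\]
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:correlation} and Corollary~\ref{cor:interval}}

\begin{proof}[Proof of Theorem~\ref{thm:correlation}]
Multiplying $g$ on the left by $\diag(-1,1)$ multiplies both $\cC_u(g;\Psi)$ and the main term by $\epsilon_u$. We may therefore assume that $g\in G$ and $\|\Psi\|_{C^{10}}\le1$. Propositions~\ref{prop:reduction} and~\ref{prop:matrix-bound}, Lemma~\ref{lem:main-term} and the bound $L_u^{-1}\ll\cL^\eps$ give
\[
\cC_u(g;\Psi)=\frac3\pi\Phi_u(\gamma_*)\Omega_T(\gamma_*^{-1}g;\Psi)+O\bigl(\cL^\eps(Z^{-2}+Z^3\cL^{-1/18})\bigr).
\]
Since $Z=\cL^{1/90}$, the error is $O(\cL^{-1/45+\eps})$. If $\det\gamma_*\le\cL$, then $\gamma_*$ is the approximant of $g$. Otherwise there is no approximant, and the main term is $O(\cL^{-1/3})$.

For fixed $g\notin\PGL_2(\QQ)$, any approximants satisfy $q(\gamma_0)\to\infty$, because a compact set contains only finitely many $\gamma$ with $q(\gamma)$ bounded. Thus $\Phi_u(\gamma_0)\to0$.
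\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $R$ has an approximant $R_0=R_{\ell_0}$. Then $R_0R=g_\ell e^{Y/T}g_\ell^{-1}$ with $\|Y\|\ll T^{1/4}$. Conjugation by $R$ inverts $R_0R$, so $Y=y_1E+y_2F$. Put $\Phi=\Phi_u(R_0)$, and define $\varrho$ as in Lemma~\ref{lem:Bessel}. Since $R$ fixes $\ell$ pointwise, \eqref{eq:displacement} gives
\begin{equation}\label{eq:rho-distance}
2T\dist(\ell(s),\ell_0)=T\dist(\ell(s),R_0R\,\ell(s))=|\varrho(s)|+O(T^{-1/2}).
\end{equation}
If there is no approximant, put $\Phi=0$ and $\varrho=0$.

Let $|\sigma|\le\cL$. The approximant of $A_\sigma$ is $1$. The isometries $R$ and $RA_\sigma$ have the same approximant, or both have none, unless one of them has an approximant at distance $\asymp T^{-3/4}$ from both. In that case the corresponding main term is $O(\kappa^{-1}T^{-1/8})$ by \eqref{eq:Omega-bound}, and it may be included or omitted. Theorem~\ref{thm:correlation} and Lemma~\ref{lem:Bessel} therefore give
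\begin{align*}
\cC_u(A_\sigma;\Psi_\kappa)+\cC_u(RA_\sigma;\Psi_\kappa)
={}&\frac3\pi\int\psi^2\Bigl\{J_0(\sigma)+\Phi J_0\bigl(\sqrt{\sigma^2+\varrho^2}\bigr)\Bigr\}\dd s\\
&+O\bigl((1+|\sigma|)\kappa^{1/4}+\kappa^{-11}\cL^{-1/50}\bigr).
\end{align*}
For $|\sigma|>\cL$, the left side and the main term are $O(\kappa^{-1}|\sigma|)$. We take $\kappa=\cL^{-1/600}$.

Fix $\sigma_0\in\RR$. Choose $\chi\in\cS(\delta)$ with $0\le\chi\le1$ and $\chi=1$ on $|\xi|\le1-2\delta$, and put $b(\xi)=e^{\ii\sigma_0\xi}\chi(\xi)$. By Lemma~\ref{lem:intermediate} and Proposition~\ref{prop:tangential},
\[
\int(\psi u_\ell)(s)\,(\psi u_\ell)(s+\sigma_0/T)\dd s=\nu(e^{\ii\sigma_0\xi})=\nu(b)+O(\delta^{1/2}+T^{-\alpha/7}).
\]
By \eqref{eq:J0}, uniformly in $\varrho$,
\[
\int\check b(\sigma)J_0\bigl(\sqrt{\sigma^2+\varrho^2}\bigr)\dd\sigma=J_0\Bigl(\sqrt{\sigma_0^2+\varrho^2}\Bigr)+O(\delta^{1/2}).
\]
Insert these formulas into \eqref{eq:Rellich2}. The total error is $O(\delta^{-C}\cL^{-1/2400}+\delta^{1/2}+T^{-\alpha/7})$. Taking $\delta$ to be a sufficiently small negative power of $\cL$, we obtain
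\begin{equation}\label{eq:shifted}
\int(\psi u_\ell)(s)\,(\psi u_\ell)\Bigl(s+\frac{\sigma_0}T\Bigr)\dd s
=\frac3\pi\int\psi^2\Bigl\{J_0(\sigma_0)+\Phi J_0\Bigl(\sqrt{\sigma_0^2+\varrho^2}\Bigr)\Bigr\}\dd s+O(\cL^{-c})
\end{equation}
with an absolute $c>0$.

By \eqref{eq:rho-distance}, the case $\sigma_0=0$ is \eqref{eq:main} for the weight $\psi^2$. A general real weight is a difference of two such squares, since $4\psi=(\psi_1+\psi)^2-(\psi_1-\psi)^2$ when $\psi_1=1$ on the support of $\psi$. Complex weights follow by linearity.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:interval}]
If $R_\ell\in\PGL_2(\QQ)$, then $\ell_0=\ell$ for large $T$. Otherwise $\Phi\to0$, as in the proof of Theorem~\ref{thm:correlation}. In both cases the right side of \eqref{eq:shifted} is
\[
\frac3\pi\bigl(1+\Phi_u(R_\ell)\bigr)J_0(\sigma_0)\int\psi^2\dd s+o(1).
\]
Take $\sigma_0=0$ and squeeze $\mathbf 1_{[a,b]}$ between squares of smooth functions. This gives the asymptotic formula.

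The factor at $p$ in \eqref{eq:Phi} is the spherical function of the local component of $u$, evaluated at distance $a\ge1$ in the tree. By RC, its absolute value is at most that of the Harish-Chandra function, namely
\[
p^{-a/2}\Bigl(1+a\frac{p-1}{p+1}\Bigr)\le\frac{2\sqrt2}3.
\]
Outside the excluded case we thus have $1-2\sqrt2/3\le1+\Phi_u(R_\ell)\le2$, and the integral is $\asymp1$.

For the sign changes we argue as in \cite{JJ,Young18}. Since $J_0(3)<0$, the left side of \eqref{eq:shifted} with $\sigma_0=3$ and $\psi\ne0$ is negative for large $T$. Choosing $\psi\ge0$ supported inside a given subinterval of $[a,b]$, we see that $u_\ell$ eventually changes sign there. This applies to any fixed number of disjoint subintervals.
\end{proof}

\end{document}
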